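\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\PP}{\operatorname{\mathbb{P}}}
\newcommand{\PE}{\operatorname{\mathbb{E}}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{condition}{Condition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Fooling constant-depth circuits with permutations that are uniform on small sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random permutation is $k$-wise uniform if the images of any $k$ points are distributed as under the uniform law. We answer the Linial--Nisan question for such permutations: polylogarithmic uniformity fools constant-depth circuits that see the whole permutation and its inverse. For circuits of size $m$ and depth $d$, the value $k = O(\log m)^{d-1} \log(m/\eps)$ guarantees error at most $\eps$, whatever the number of points. At fixed depth and polynomially small error, this order is optimal. The proof has two parts. A second-moment computation in the representations of the symmetric group carries Fourier tail bounds over from the Boolean cube with the loss of constant factors only. An induction over the gates then converts mean-square approximation into sandwiching polynomials, without raising the degree from one layer to the next. The same bound follows for combinatorial designs of arbitrary block size.

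\medskip\noindent
\textit{Keywords}: $k$-wise uniform permutations; constant-depth circuits; sandwiching polynomials; symmetric group; designs
\end{abstract}

\section{Introduction}

When a random permutation is too expensive to draw or to store, one has to know what a cheaper one can be trusted to do. The usual substitute is a permutation that looks uniform on every set of $k$ points. Families with this property and of size $n^{O(k)}$ exist on $n$ points \cite{klp}. Approximate versions can be evaluated efficiently \cite{knr}, and they also serve as a benchmark for ciphers built from random reversible gates \cite{ghko}. The definition protects against an observer who reads $k$ values. It says nothing directly about an observer who reads all of them but has little computing power.

For random bits, the corresponding question was raised by Linial and Nisan \cite{ln} in their work on approximate inclusion--exclusion. They conjectured that polylogarithmic independence fools circuits of polynomial size and constant depth. Bazzi \cite{bazzi} proved this at depth two, Razborov \cite{razborov} shortened his proof, and Braverman \cite{braverman} treated every depth. After the refinements of Tal \cite{tal} and of Harsha and Srinivasan \cite{hs}, the published bound for size $m$, depth $d$ and error $\eps$ is $(\log m)^{3d+O(1)} \log(1/\eps)$. A construction attributed to Mansour in \cite{lv} shows that the order $(\log m)^{d-1} \log(1/\eps)$ is necessary.

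These theorems do not cover permutations. The values of a uniform permutation are close to independent on small sets, yet a circuit of depth two tells them from independent values by looking for a collision. Nor do equal $k$-dimensional margins protect against circuits in general: a single OR gate can separate two laws on $n$ bits whose margins agree up to order $\Omega(\sqrt{n})$ \cite{bivw}. Finally, the proofs on the cube rest on Fourier tail bounds \cite{lmn,tal} obtained from the switching lemma, whose classical analogue for bijections \cite{kpw,pbi} leaves only a polynomially small fraction of the points free. We are not aware of an earlier polylogarithmic bound for permutations.

This paper makes three contributions. First, we prove that constant-depth circuits have the same Fourier tail bound on the symmetric group as on the cube, up to absolute constants. Second, we deduce that $O(\log m)^{d-1} \log(m/\eps)$-wise uniform permutations fool these circuits. We avoid the probabilistic polynomials of \cite{braverman,tal,hs}, which are responsible for the factor $3$ in the exponent, and work with a single orthogonal projection throughout. Third, we show that the bound has the right order when $\eps$ is polynomially small. At constant error, a factor $\log m$ remains between our upper and lower bounds.

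Section~\ref{sec:setting} fixes the notation and states the main theorem. The Fourier tail bound is the subject of Section~\ref{sec:tails}, and the passage to sandwiching polynomials is made in Section~\ref{sec:sandwich}. Section~\ref{sec:lower} contains the lower bound and Section~\ref{sec:designs} the consequences for designs and for approximately uniform permutations. Two remaining questions are stated in Section~\ref{sec:conclusion}. All proofs are in Appendix~\ref{sec:proofs}.

\section{Bounded uniformity and constant-depth circuits}
\label{sec:setting}

Logarithms are in base $2$. Write $[n] = \{1, \ldots, n\}$ and let $S_n$ be the group of permutations of $[n]$, with $(\pi\tau)(i) = \pi(\tau(i))$. For functions on $S_n$, the symbols $\PP$, $\PE$, $\langle \,\cdot\,, \,\cdot\, \rangle$ and $\|\,\cdot\,\|$ refer to the uniform law and its $L^2$ space, while $\PE_Q$ is expectation under another law $Q$.

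A \emph{cylinder} of order $r \ge 0$ is a set
\begin{equation}
\label{eq:cylinder}
  \{ \pi \in S_n \mid \pi(i_1) = j_1, \ldots, \pi(i_r) = j_r \},
\end{equation}
where $i_1, \ldots, i_r$ are distinct and so are $j_1, \ldots, j_r$. Let $V_k$ be the real linear span of the indicators of the cylinders of order at most $k$, and let $\Pi_k$ be the orthogonal projection onto $V_k$. The elements of $V_k$ are the polynomials of degree at most $k$ in the entries of the permutation matrix. In particular, the product of an element of $V_k$ and an element of $V_l$ lies in $V_{k+l}$, and $V_k$ contains all functions when $k \ge n$. A law $Q$ on $S_n$ is \emph{$k$-wise uniform} if $\PE_Q p = \PE p$ for all $p \in V_k$.

A \emph{circuit} is a directed acyclic graph without multiple edges and with a unique sink, the output. Its sources are the inputs. The other nodes are AND or OR gates of arbitrary fan-in, and any wire may carry a negation. The \emph{size} is the number of nodes, inputs included. The \emph{depth} of a node is the largest number of gates on a path ending at that node, and the depth of the circuit is that of its output. In a circuit on $S_n$, each input is a function
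\begin{equation}
\label{eq:inputs}
  \un\{ \pi(i) \in A \} \qquad \text{or} \qquad \un\{ \pi^{-1}(i) \in A \},
  \qquad i \in [n], \ A \subset [n].
\end{equation}
This covers the entries of the permutation matrix, as well as the bits in the tables of $\pi$ and $\pi^{-1}$ under any encoding of the values. The functions in \eqref{eq:inputs} and their complements belong to $V_1$.

We say that $Q$ \emph{$\eps$-fools} $f$ if $\lvert \PE_Q f - \PE f \rvert \le \eps$. As on the cube \cite{bazzi,bgp}, this property is obtained by enclosing $f$ between two polynomials with nearly equal means.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n \ge 1$, $m \ge 2$, $d \ge 2$ and $0 < \eps \le 1/2$, and let $k$ be an integer with
\begin{equation}
\label{eq:k}
  k \ge (C \log m)^{d-1} \log(m/\eps).
\end{equation}
If $f : S_n \to \{0,1\}$ is computed by a circuit of size at most $m$ and depth at most $d$, then there exist $p^-, p^+ \in V_k$ such that
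\[
  p^- \le f \le p^+ \quad \text{on } S_n, \qquad \PE(p^+ - p^-) \le \eps.
\]
Consequently, every $k$-wise uniform law on $S_n$ $\eps$-fools $f$.
\end{theorem}

The number of points does not appear in \eqref{eq:k}. For circuits of constant depth and of size polynomial or quasi-polynomial in $n$, uniformity of order $(\log n)^{O(1)}$ is enough for error $1/n$.

\section{Fourier tails on the symmetric group}
\label{sec:tails}

For $g : \{0,1\}^h \to \mathbb{R}$, let $W^{>t}(g) = \sum_{\lvert B \rvert > t} \widehat{g}(B)^2$, where the $\widehat{g}(B)$, for $B \subset [h]$, are the Fourier--Walsh coefficients of $g$ under the uniform law. We use the following theorem of Tal \cite{tal}, which sharpens that of Linial, Mansour and Nisan \cite{lmn}. There is an absolute constant $c \ge 1$ such that, for $m, d \ge 2$, every function $g : \{0,1\}^h \to \{0,1\}$ computed from the coordinates by a circuit of size at most $m$ and depth at most $d$ satisfies
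\begin{equation}
\label{eq:tal}
  W^{>t}(g) \le 2 \cdot 2^{-t / (c \log m)^{d-1}}, \qquad t \ge 1.
\end{equation}
Moving negations to the inputs and arranging the gates in alternating layers changes the size polynomially, which affects only the value of $c$.

The symmetric group contains many cubes. Put $h = \lfloor n/2 \rfloor$ and call \emph{matching} a sequence $M = (e_1, \ldots, e_h)$ of disjoint transpositions. For $f : S_n \to \mathbb{R}$ and $\pi \in S_n$, define
\[
  f_{\pi, M}(x) = f(\pi e_1^{x_1} \cdots e_h^{x_h}), \qquad x \in \{0,1\}^h.
\]
Random cubes of this kind are used by Filmus \cite{filmus} to study Boolean functions close to $V_1$. The next proposition shows that they detect the part of $f$ above any given degree, with constants that depend neither on that degree nor on $n$.

\begin{proposition}
\label{prop:transfer}
Let $\pi$ and $M$ be independent and uniformly distributed. For every $f : S_n \to \mathbb{R}$ and every integer $t \ge 1$,
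\[
  \| f - \Pi_{8t} f \|^2 \le 16 \, \PE_{\pi, M} W^{>t}(f_{\pi, M}).
\]
\end{proposition}

On each of these cubes, an input of the form \eqref{eq:inputs} depends on at most one coordinate. Circuits therefore keep their size and depth, and \eqref{eq:tal} applies.

\begin{cor}
\label{cor:tails}
Let $m, d \ge 2$. If $f : S_n \to \{0,1\}$ is computed by a circuit of size at most $m$ and depth at most $d$, then, for every integer $t \ge 1$,
\[
  \| f - \Pi_{8t} f \|^2 \le 32 \cdot 2^{-t / (c \log m)^{d-1}}.
\]
\end{cor}

\section{From mean-square approximation to sandwiching polynomials}
\label{sec:sandwich}

Corollary~\ref{cor:tails} controls the error $f - \Pi_{8t} f$ under the uniform law only. A $k$-wise uniform law may live on a tiny part of $S_n$, where that error could be large. We exclude this by dominating the squared error, at every point, by a low-degree polynomial with small mean.

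The argument does not involve the group structure. Let $\Omega$ be a finite probability space in which all points have positive mass. Let $\mathcal{V}$ be a linear space of real functions on $\Omega$ that contains the constants, and let $\Pi$ be the orthogonal projection onto $\mathcal{V}$. Fix a circuit whose inputs are arbitrary functions $\Omega \to \{0,1\}$ and whose output is a gate. The two \emph{literals} of a node are the function $g$ computed there and its complement $1 - g$. Let $\mathcal{C}$ be the set of all products of literals of nodes other than the output, the empty product included.

\begin{condition}[Approximation of conjunctions]
\label{as:approx}
The number $\delta \ge 0$ is such that $\| u - \Pi u \|^2 \le \delta$ for all $u \in \mathcal{C}$.
\end{condition}

Let $\Sigma$ be the cone of finite sums of functions $z p^2$, where $z$ is a literal of an input and $p \in \mathcal{V}$.

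\begin{proposition}
\label{prop:dominate}
Suppose that the circuit computes $f$ and has size at most $m$ and depth at most $d$. Under Condition~\ref{as:approx}, there exists $\sigma \in \Sigma$ such that
\[
  (f - \Pi f)^2 \le \sigma \quad \text{on } \Omega,
  \qquad
  \PE \sigma \le 2 m^{2d} \delta.
\]
\end{proposition}

The proof splits a conjunction according to the first child of a gate that takes a given value. Razborov \cite{razborov} uses this decomposition at the output of a depth-two circuit. Here it is applied at every layer, and all pieces are projected onto the same space $\mathcal{V}$. Since $\Pi$ is linear, the projected pieces add up exactly. Each layer then costs a factor $m^2$ in the mean of $\sigma$ and nothing in its degree.

On $S_n$, we take $\mathcal{V} = V_{8t}$, so that $\Sigma \subset V_{16t+1}$. The exponential decay in Corollary~\ref{cor:tails} absorbs the factor $m^{2d}$, and Theorem~\ref{thm:main} follows.

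\begin{remark}
The proof gives more than closeness of the means. With $t$ as in \eqref{eq:t} below, we have $\PE_Q (f - \Pi_{8t} f)^2 \le \PE_Q \sigma = \PE \sigma \le \eps^2/4$ for every $k$-wise uniform law $Q$. The least-squares predictor of $f$ under the uniform law thus remains accurate under all of these laws.
\end{remark}

\section{A matching lower bound}
\label{sec:lower}

Let $k^*(n, m, d, \eps)$ be the least $k$ such that every $k$-wise uniform law on $S_n$ $\eps$-fools every circuit of size at most $m$ and depth at most $d$. To bound it from below, we use a conjunction of parities, as on the cube \cite{lv}. The parities of the values of a permutation are not exactly independent, so the law has to be adapted in order to be exactly $k$-wise uniform.

\begin{proposition}
\label{prop:lower}
Let $d \ge 2$, $w \ge 2$ and $s \ge 1$ be integers, put $L = s w^{d-1}$, and let $n > 2L^2$. There exist an $(L-1)$-wise uniform law $Q$ on $S_n$ and a circuit $f$ of depth $d$ and size at most $2^{w+1} L$ such that $\PE_Q f - \PE f \ge 2^{-s-1}$.
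\end{proposition}

\begin{cor}
\label{cor:sharp}
For every $d \ge 2$ there are positive constants $a_d$, $b_d$ and $m_d$ such that, for $m \ge m_d$, $n \ge m^2$ and $2^{-\sqrt{m}} \le \eps \le 1/8$,
\[
  a_d (\log m)^{d-1} \log(1/\eps)
  \le k^*(n, m, d, \eps) \le
  b_d (\log m)^{d-1} \log(m/\eps).
\]
If moreover $\eps \le 1/m$, then $k^*(n, m, d, \eps)$ has the exact order $(\log m)^{d-1} \log(1/\eps)$.
\end{cor}

\section{Designs and approximately uniform permutations}
\label{sec:designs}

A random $b$-element subset $B$ of $[n]$ is a \emph{$k$-design} if every set of at most $k$ points is contained in $B$ with the same probability as in a uniformly chosen $b$-element subset. A uniformly chosen block of a $k$-$(n, b, \lambda)$ design is an example. Every $k$-design is the image of a $k$-wise uniform permutation, which gives the following result for all block sizes.

\begin{cor}
\label{cor:designs}
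Let $m$, $d$, $\eps$ and $k$ be as in Theorem~\ref{thm:main}, and let $0 \le b \le n$. Let $B$ be a $k$-design and let $B'$ be uniformly distributed, both on the $b$-element subsets of $[n]$. If $f$ is computed from the indicators $\un\{i \in B\}$ by a circuit of size at most $m$ and depth at most $d$, then $\lvert \PE f(B) - \PE f(B') \rvert \le \eps$.
\end{cor}

For $k \le n$, a law on $S_n$ is \emph{$\eta$-almost $k$-wise uniform} if the images of any $k$ distinct points are within total variation distance $\eta$ of their distribution under the uniform law. Alon and Lovett \cite{al} show that, for an absolute constant $c'$, such a law is within total variation distance $n^{c'k} \eta$ of a $k$-wise uniform one. Theorem~\ref{thm:main} and the triangle inequality then yield the next statement.

\begin{cor}
\label{cor:almost}
Let $m$, $d$, $\eps$ and $k \le n$ be as in Theorem~\ref{thm:main}. Every $(\eps n^{-c'k})$-almost $k$-wise uniform law on $S_n$ $2\eps$-fools all circuits of size at most $m$ and depth at most $d$.
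\end{cor}

When $n$ is a power of two, the explicit families of Kaplan, Naor and Reingold \cite{knr} are $\eta$-almost $k$-wise uniform with a seed of $O(k \log n + \log(1/\eta))$ bits. They therefore meet the assumption of Corollary~\ref{cor:almost} with $O(k \log n)$ bits.

\section{Conclusion}
\label{sec:conclusion}

A constant-depth circuit cannot distinguish a uniform permutation from one that is uniform on sets of polylogarithmic size, even with access to the whole permutation and its inverse. At fixed depth and polynomially small error, we have determined the required order of uniformity up to a constant factor.

Two questions are not settled here. At constant error, Corollary~\ref{cor:sharp} places $k^*$ between the orders $(\log m)^{d-1}$ and $(\log m)^d$, and the gap comes from the factor $m^{2d}$ in Proposition~\ref{prop:dominate}. In addition, the accuracy required in Corollary~\ref{cor:almost} depends on $n$, whereas the bound of Theorem~\ref{thm:main} does not. We do not know whether that dependence is needed.

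\appendix

\section{Proofs}
\label{sec:proofs}

We need three standard facts about $L^2(S_n)$. For $\tau \in S_n$, let $(R_\tau f)(\pi) = f(\pi \tau)$. This defines an orthogonal representation. Let $U_\lambda$ be its isotypic component indexed by the partition $\lambda = (\lambda_1 \ge \lambda_2 \ge \cdots)$ of $n$. For an operator $A$ preserving $U_\lambda$, let $\tr_\lambda A$ be the trace of its restriction to $U_\lambda$, divided by $\dim U_\lambda$.
\begin{enumerate}
\item[(i)] The space $L^2(S_n)$ is the orthogonal sum of the spaces $U_\lambda$. An operator $\sum_\tau \gamma(\tau) R_\tau$ with $\gamma$ constant on conjugacy classes acts on each $U_\lambda$ as a scalar.
\item[(ii)] We have $V_k = \bigoplus_{\lambda_1 \ge n-k} U_\lambda$; see \cite{efp}.
\item[(iii)] For a transposition $e$, Frobenius' formula gives $\tr_\lambda R_e = \binom{n}{2}^{-1} \sum_i \sum_{j=1}^{\lambda_i} (j - i)$; see \cite{ds}.
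\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
If $n \le 8$, the left-hand side vanishes. Assume that $n > 8$.

\medskip\noindent\underline{Step 1.}
We express the right-hand side through an operator that is scalar on each $U_\lambda$. For a transposition $e$, the operator $P_e = (I - R_e)/2$ is an orthogonal projection. For a matching $M = (e_1, \ldots, e_h)$, the projections $P_{e_1}, \ldots, P_{e_h}$ commute. Put $N_M = P_{e_1} + \cdots + P_{e_h}$, and let $T_M$ be the spectral projection of $N_M$ for the eigenvalues larger than $t$.

Passing from $f$ to $R_{e_j} f$ flips the $j$-th coordinate in $f_{\pi, M}$. Hence $N_M$ multiplies the Walsh coefficient of $f_{\pi, M}$ at $B \subset [h]$ by $\lvert B \rvert$, and $T_M$ retains exactly the coefficients with $\lvert B \rvert > t$. For fixed $x$ and $M$, the permutation $\pi e_1^{x_1} \cdots e_h^{x_h}$ is uniform. By Parseval's identity,
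\[
  \langle f, T_M f \rangle = \| T_M f \|^2 = \PE_\pi W^{>t}(f_{\pi, M}).
\]

The operator $T_M$ is a polynomial in $N_M$, so it is a linear combination of the operators $R_\tau$. Conjugating $T_M$ by $R_\tau$ amounts to conjugating $M$ by $\tau$, and $S_n$ acts transitively on matchings. By (i), the average $T = \PE_M T_M$ acts on $U_\lambda$ as a scalar $\theta_\lambda$. Moreover, $\theta_\lambda = \tr_\lambda T_M \ge 0$ for every $M$. Writing $f_\lambda$ for the component of $f$ in $U_\lambda$, we get
\[
  \PE_{\pi, M} W^{>t}(f_{\pi, M}) = \sum_\lambda \theta_\lambda \| f_\lambda \|^2.
\]
By (ii), it suffices to prove that $\theta_\lambda \ge 1/16$ whenever $n - \lambda_1 > 8t$.

\medskip\noindent\underline{Step 2.}
Fix such a partition $\lambda$ and a matching $M$. Let $X$ be a uniformly chosen eigenvalue of $N_M$ on $U_\lambda$, counted with multiplicity. Then $X \ge 0$ and $\theta_\lambda = \PP(X > t)$. We compute two moments of $X$. By (iii),
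\[
  \tr_\lambda R_e
  \le \frac{\sum_i \lambda_i (\lambda_i - 1)}{n(n-1)}
  \le \frac{\lambda_1 - 1}{n - 1}.
\]
The number $\alpha = \tr_\lambda P_e$ is therefore at least $(n - \lambda_1) / \{2(n-1)\}$. Since $h \ge (n-1)/2$, the mean $\mu = \PE X$ satisfies
\begin{equation}
\label{eq:mean}
  \mu = h \alpha \ge \frac{n - \lambda_1}{4} > 2t.
\end{equation}

All ordered pairs $(e, e')$ of disjoint transpositions are conjugate, so $\beta = \tr_\lambda (P_e P_{e'})$ is the same for all of them. By (i), the sum of $P_{e'}$ over all transpositions $e'$ acts on $U_\lambda$ as a scalar, which must be $\binom{n}{2} \alpha$. The product of two orthogonal projections has nonnegative trace. For fixed $e$, we may thus discard the transpositions that meet $e$, and obtain
\[
  \binom{n}{2} \alpha^2
  = \sum_{e'} \tr_\lambda (P_e P_{e'})
  \ge \binom{n-2}{2} \beta.
\]
Using $(h-1)/h \le (n-2)/n$ and $\mu \ge 1$, we find
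\begin{equation}
\label{eq:second}
  \PE X^2 = h \alpha + h(h-1) \beta
  \le \mu + \frac{n-1}{n-3} \, \mu^2
  \le 4 \mu^2.
\end{equation}

\medskip\noindent\underline{Step 3.}
By \eqref{eq:mean}, \eqref{eq:second} and the Paley--Zygmund inequality,
\[
  \theta_\lambda = \PP(X > t) \ge \PP(X > \mu/2) \ge \frac{\mu^2}{4 \PE X^2} \ge \frac{1}{16}.
  \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tails}]
Fix $\pi$ and $M$, and write $\tau_x = e_1^{x_1} \cdots e_h^{x_h}$. The permutation $\tau_x$ is an involution, and its value at a given point depends on at most one coordinate of $x$. The same is then true of
\[
  (\pi \tau_x)(i) = \pi(\tau_x(i))
  \qquad \text{and} \qquad
  (\pi \tau_x)^{-1}(i) = \tau_x(\pi^{-1}(i)).
\]
Each input in \eqref{eq:inputs} thus becomes a constant, a coordinate of $x$, or the complement of a coordinate. It follows that $f_{\pi, M}$ is constant or is computed by a circuit of size at most $m$ and depth at most $d$. Apply \eqref{eq:tal} to $f_{\pi, M}$ and use Proposition~\ref{prop:transfer}.
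\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dominate}]
We first prove the following claim by induction on $j$. If $\ell$ is a literal of a node of depth at most $j$, and if $u \in \mathcal{C}$ satisfies $\ell u = 0$ on $\Omega$, then there exists $\sigma(\ell, u) \in \Sigma$ with
\begin{equation}
\label{eq:claim}
  \ell \, (\Pi u)^2 \le \sigma(\ell, u) \quad \text{on } \Omega,
  \qquad
  \PE \sigma(\ell, u) \le m^{2j} \delta.
\end{equation}

If the node is an input, take $\sigma(\ell, u) = \ell \, (\Pi u)^2$. Since $\ell u = 0$, this function equals $\ell \, (u - \Pi u)^2$, and its mean is at most $\delta$ by Condition~\ref{as:approx}.

Otherwise, De Morgan's laws express $\ell$ as the disjunction or the conjunction of $r \le m$ literals $\ell_1, \ldots, \ell_r$ of the children of the node. These children have depth at most $j - 1$, and none of them is the output.

Suppose that $\ell$ is the disjunction. Then $\ell_i u = 0$ for every $i$, and $\ell \le \ell_1 + \cdots + \ell_r$. The function $\sigma(\ell, u) = \sum_i \sigma(\ell_i, u)$ satisfies \eqref{eq:claim}.

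Suppose that $\ell = \ell_1 \cdots \ell_r$. Put
\[
  u_i = u \, \ell_1 \cdots \ell_{i-1} (1 - \ell_i), \qquad i = 1, \ldots, r.
\]
Then $u_i \in \mathcal{C}$ and $\ell_i u_i = 0$, and the sum telescopes to $\sum_i u_i = u (1 - \ell) = u$. By linearity, $\Pi u = \sum_i \Pi u_i$ at every point of $\Omega$. The Cauchy--Schwarz inequality and the bound $\ell \le \ell_i$ give
\[
  \ell \, (\Pi u)^2
  \le r \sum_{i=1}^r \ell_i \, (\Pi u_i)^2
  \le r \sum_{i=1}^r \sigma(\ell_i, u_i).
\]
The right-hand side belongs to $\Sigma$ and has mean at most $r^2 m^{2(j-1)} \delta \le m^{2j} \delta$. This proves the claim.

Since $\Pi 1 = 1$, the function $(f - \Pi f)^2$ is unchanged when $f$ is replaced by $1 - f$. We may therefore assume that $f = \ell_1 \cdots \ell_r$ is a conjunction of literals of the children of the output. In particular, $f \in \mathcal{C}$. As $f$ takes only the values $0$ and $1$,
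\begin{equation}
\label{eq:split}
  (f - \Pi f)^2 = (1 - f) (\Pi f)^2 + f \, (1 - \Pi f)^2.
\end{equation}
The first term is at most $\sigma(1 - f, f)$, whose mean is at most $m^{2d} \delta$. For the second term, let $v_i = \ell_1 \cdots \ell_{i-1} (1 - \ell_i) \in \mathcal{C}$. We have $\ell_i v_i = 0$ and $1 - \Pi f = \sum_i \Pi v_i$, whence
\[
  f \, (1 - \Pi f)^2
  \le r \sum_{i=1}^r \ell_i \, (\Pi v_i)^2
  \le r \sum_{i=1}^r \sigma(\ell_i, v_i).
\]
The mean of the last expression is again at most $m^{2d} \delta$. Adding the two bounds in \eqref{eq:split} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the output is an input, then $f \in V_1$ and we take $p^- = p^+ = f$. Otherwise, put $D = (c \log m)^{d-1} \ge 1$ and
\begin{equation}
\label{eq:t}
  t = \bigl\lceil D \, \{ 8 + 2d \log m + 2 \log(1/\eps) \} \bigr\rceil.
\end{equation}
We apply Proposition~\ref{prop:dominate} with $\Omega = S_n$ and $\mathcal{V} = V_{8t}$.

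Every node other than the output has depth at most $d - 1$. A nonconstant function $u \in \mathcal{C}$ is therefore computed by a circuit of size at most $m$ and depth at most $d$: replace the output by an AND gate over the literals occurring in $u$, and delete the nodes that are no longer used. By Corollary~\ref{cor:tails}, Condition~\ref{as:approx} holds with $\delta = 32 \cdot 2^{-t/D}$. Since the literals of the inputs lie in $V_1$, we obtain $\sigma \in V_{16t+1}$ with
\[
  (f - \Pi_{8t} f)^2 \le \sigma,
  \qquad
  \PE \sigma \le 64 \, m^{2d} \, 2^{-t/D} \le \eps^2 / 4.
\]

For every real $y$, we have $\lvert y \rvert \le \eps/4 + y^2/\eps$. The polynomials
\[
  p^{\pm} = \Pi_{8t} f \pm (\eps/4 + \sigma/\eps) \in V_{16t+1}
\]
thus satisfy $p^- \le f \le p^+$ and $\PE(p^+ - p^-) = \eps/2 + 2 \PE \sigma / \eps \le \eps$.

It remains to bound the degree. Since $\log(m/\eps) \ge 2$ and $d \ge 2$, the expression in braces in \eqref{eq:t} is at most $4d \log(m/\eps)$. Using $d \le 2^{d-1}$, we get
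\[
  16t + 1
  \le 64 \, d D \log(m/\eps) + 17
  \le 70 \, d D \log(m/\eps)
  \le (140 \, c \log m)^{d-1} \log(m/\eps).
\]
Hence $p^{\pm} \in V_k$ when $C = 140c$. Finally, if $Q$ is $k$-wise uniform, both $\PE_Q f$ and $\PE f$ lie in the interval $[\PE p^-, \PE p^+]$, whose length is at most $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
\underline{Step 1.}
We construct the law. Call the sets $\{2j-1, 2j\}$, for $1 \le j \le \lfloor n/2 \rfloor$, \emph{pairs}. Let $G$ be the event that $\pi(1), \ldots, \pi(L)$ belong to $L$ different pairs. By the union bound,
\[
  1 - \PP(G) \le \frac{L}{n} + \binom{L}{2} \frac{1}{n-1} \le \frac{L^2}{n-1} \le \frac{1}{2}.
\]
Put $y_i = \un\{ \pi(i) \text{ is odd} \}$ and $\varphi = \un_G \, (-1)^{y_1 + \cdots + y_L}$.

Let $Z$ be a cylinder as in \eqref{eq:cylinder}, of order $r < L$. For $\pi \in G \cap Z$, there is a least index $i \le L$ such that the pair containing $\pi(i)$ contains none of $j_1, \ldots, j_r$. Compose $\pi$ on the left with the transposition of that pair. The resulting permutation is still in $Z$, and each of its first $L$ values is in the same pair as before. It is therefore in $G$ and determines the same index $i$. This defines an involution of $G \cap Z$ that changes exactly one of $y_1, \ldots, y_L$. Hence $\PE[\varphi \un_Z] = 0$. Since this includes the case $r = 0$, the nonnegative function $1 + \varphi$ is the density of a law $Q$, and $Q$ is $(L-1)$-wise uniform.

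\medskip\noindent\underline{Step 2.}
We construct the test. Split $y_1, \ldots, y_L$ into $s$ blocks of length $w^{d-1}$, and let $f$ be the indicator that every block has an even sum. Given $G$ and the pairs containing $\pi(1), \ldots, \pi(L)$, the vector $(y_1, \ldots, y_L)$ is uniform on $\{0,1\}^L$. Since $\varphi f = \un_G f$, we get
\[
  \PE_Q f - \PE f = \PE[\varphi f] = 2^{-s} \PP(G) \ge 2^{-s-1}.
\]

\medskip\noindent\underline{Step 3.}
We bound the size and depth of $f$. Place each block at the leaves of a complete $w$-ary tree of height $d - 1$. The \emph{value} of a vertex is the sum modulo $2$ of the leaves below it. For an internal vertex $v$ and $a \in \{0,1\}^w$, let $F_{v,a}$ be the indicator that the children of $v$ have the values $a_1, \ldots, a_w$.

At height $1$, the function $F_{v,a}$ is a conjunction of literals of inputs. At greater heights, the $i$-th child $v_i$ of $v$ has the value $a_i$ if and only if $F_{v_i, a'} = 0$ for every $a'$ whose sum differs from $a_i$ modulo $2$. So $F_{v,a}$ is a single AND gate over negations of gates attached to the children of $v$. Likewise, $f$ is the conjunction of the functions $1 - F_{v,a}$, where $v$ is a root and $a$ has an odd sum. This circuit has depth $d$. There are fewer than $L$ internal vertices, so its size is at most $L + 2^w L + 1 \le 2^{w+1} L$.
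\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
The upper bound is Theorem~\ref{thm:main}. For the lower bound, take $w = \lfloor (\log m)/4 \rfloor$ and $s = \lfloor \log(1/\eps) \rfloor - 2$. Then $s \ge 1$ and $\frac{1}{4} \log(1/\eps) \le s \le \sqrt{m}$, while $2^{-s-1} \ge 2 \eps$. If $m$ is large in terms of $d$, we have $w \ge \max\{2, (\log m)/8\}$, and $L = s w^{d-1}$ satisfies
\[
  2^{w+1} L \le 2 m^{3/4} (\log m)^{d-1} \le m.
\]
In particular, $2L^2 < m^2 \le n$. Proposition~\ref{prop:lower} now gives
\[
  k^*(n, m, d, \eps) \ge L \ge \tfrac{1}{4} \, 8^{1-d} (\log m)^{d-1} \log(1/\eps).
\]
For the last assertion, note that $\log(m/\eps) \le 2 \log(1/\eps)$ when $\eps \le 1/m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:designs}]
Let $J \subset I \subset [n]$ with $\lvert I \rvert \le k$. By inclusion--exclusion,
\[
  \PP(B \cap I = J)
  = \sum_{J \subset J' \subset I} (-1)^{\lvert J' \setminus J \rvert} \PP(J' \subset B)
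  = \PP(B' \cap I = J).
\]
Given $B$, choose $\pi$ uniformly among the permutations that map $B$ onto $[b]$. The same construction applied to $B'$ produces a uniform permutation. The conditional probability, given $B$, that $\pi$ belongs to the cylinder \eqref{eq:cylinder} depends on $B$ only through $B \cap \{i_1, \ldots, i_r\}$. By the identity above, $\pi$ is therefore $k$-wise uniform. Since $\un\{i \in B\} = \un\{\pi(i) \in [b]\}$ is an input of the form \eqref{eq:inputs}, Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
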